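\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\def\R{\mathbb{R}}\def\C{\mathbb{C}}\def\P{{\rm P}}\def\E{{\rm E}}
\def\cR{\mathcal{R}}\def\1{\mathbf{1}}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Pf}{Pf}\DeclareMathOperator{\erfc}{erfc}
\DeclareMathOperator{\erf}{erf}\DeclareMathOperator{\im}{Im}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\title{Real eigenvalues of real random matrices\\ and annihilating Brownian motions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the real eigenvalues of the real elliptic Ginibre ensemble. For every matrix size, we show that they have exactly the law of annihilating Brownian motions started from the spectrum of the Gaussian orthogonal ensemble, at a time fixed by the hermiticity parameter. A relation of this kind was known as a coincidence between large $N$ limits. We also give a multiplicative counterpart, which follows from a formula for isotropic real matrices with arbitrary singular values. As applications, we prove the square-root law and bulk universality for the real eigenvalues of the single ring model, and a monotonicity property of real eigenvalues under matrix products.
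\end{abstract}

\section{Introduction}

An $N\times N$ matrix with independent standard real Gaussian entries (the real Ginibre ensemble) has on average about $\sqrt{2N/\pi}$ real eigenvalues. This was discovered by Edelman, Kostlan and Shub \cite{EKS}. The joint density of all eigenvalues is due to Lehmann and Sommers \cite{LS} and Edelman \cite{Ed}, and the real ones form a Pfaffian point process \cite{FN,BS}. Tribe and Zaboronski \cite{TZ1} noticed that its bulk limit is also a fixed-time law of \emph{annihilating Brownian motions}, that is, independent Brownian particles on the line which disappear in pairs when they meet. A similar agreement holds at the edge \cite{GPTZ}. Both were found by comparing limiting kernels. The obvious explanation fails: when the entries perform Brownian motions, the two-time correlations of the real eigenvalues are not those of the annihilating system \cite{TZ2}. To our knowledge, it has remained open whether the two systems are related before the limit, and what plays the role of time.

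We answer this question by changing the hermiticity of the matrix. Our starting point is the work of Yabuoku \cite{Y}. For the complex elliptic matrix Brownian motion with hermiticity parameter $\tau$, he obtained
\begin{equation}\label{sde}
d\lambda_i=dM_i+\tau\sum_{j\ne i}\frac{dt}{\lambda_i-\lambda_j},\qquad
d\langle M_i,M_j\rangle=\tau\delta_{ij}\,dt,\qquad
d\langle M_i,\overline{M_j}\rangle=\mathcal O_{ij}\,dt ,
\end{equation}
where $\mathcal O_{ij}$ are the eigenvector overlaps. The terms carrying $\tau$ are those of Dyson's model and involve no eigenvectors. In analytic form, the operator $\Box=\sum_{k,l}\partial_{X_{kl}}\partial_{X_{lk}}$ acts on functions of the spectrum as the flat Laplacian conjugated by the Vandermonde determinant, an identity which goes back to Harish-Chandra \cite{HC}. Being algebraic, it applies to real matrices too. There a conjugate pair $u\pm iv$ sees the operator $\partial_u^2-\partial_v^2$. We find that integrating out such a pair leaves only a boundary term at $v=0$, and that this term is the annihilation flux of two Brownian particles.

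A second family of problems concerns isotropic matrices, whose law is invariant under left and right multiplication by orthogonal matrices. The basic example is the single ring model \cite{GKZ}, in which the singular values are prescribed. Tarnowski \cite{Ta} argued heuristically that the density of real eigenvalues is proportional to the square root of the density of complex ones. The rigorous results that we know for isotropic matrices treat exactly solvable cases, such as products of Ginibre or truncated orthogonal matrices \cite{Si,LMS,FS}. Lakshminarayan \cite{La} observed numerically that real eigenvalues become more likely as factors are added to a product. The probability that all are real tends to one \cite{Fo,Re}, but we know of no proof of monotonicity.

Our main result, Theorem \ref{thm1}, is an exact identity in law, for every $N$ and $\tau$, between the real eigenvalues of the real elliptic ensemble and annihilating Brownian motions. Theorem \ref{thm2} is its counterpart for Brownian motion on $GL(N,\R)$. It comes from Theorem \ref{thm3}, which expresses the law of the real eigenvalues of an isotropic matrix through the diagonal of its QR decomposition. For complex matrices, an exact relation between singular values and eigenvalues was found by Kieburg and K\"osters \cite{KK}. From Theorem \ref{thm3} we deduce the square-root law and bulk universality in the single ring model (Theorem \ref{thm4}), as well as the monotonicity (Corollary \ref{cor1}).

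Section 2 contains the statements and Section 3 the proofs. Facts on Pfaffians, matrix decompositions and Haar matrices are collected in the Appendix.

\section{Settings and Main Results}

For a real matrix $X$, let $\cR(X)$ be the set of its real eigenvalues and $n(X)$ their number. We write $\Delta(y)=\prod_{p<q}(y_q-y_p)$. Brownian motions are standard, and $h$ always denotes a bounded Borel function on $\R$. The law of a finite random set $\xi$ is determined by the expectations $\E\prod_{x\in\xi}h(x)$.

Let $G$ be an $N\times N$ real Ginibre matrix, $S=(G+G^T)/2$ and $W=(G-G^T)/2$. Then $S$ belongs to the Gaussian orthogonal ensemble, and the real elliptic ensemble is
\[
J_\tau=\sqrt{1+\tau}\,S+\sqrt{1-\tau}\,W,\qquad -1<\tau\le1 .
\]

\begin{theorem}\label{thm1}
Let $(\xi_t)_{t\ge0}$ be annihilating Brownian motions started from the $N$ eigenvalues of $S$. For all $N\ge1$ and $-1<\tau\le1$,
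\[
\frac{\sqrt2}{1+\tau}\,\cR(J_\tau)\overset{(d)}{=}\xi_t,\qquad t=\frac{1-\tau}{1+\tau}.
\]
In particular $\sqrt2\,\cR(G)$ has the law of $\xi_1$.
\end{theorem}

\begin{rem}
The identity concerns each fixed $\tau$, and not the path $\tau\mapsto J_\tau$. Since particles can only disappear, it shows that $n(J_\tau)$ is stochastically increasing in $\tau$. Edelman's value $\P(n(G)=N)=2^{-N(N-1)/4}$ becomes the probability of no collision before time $1$.
\end{rem}

Next let $N\ge2$. Let $Y$ solve the Stratonovich equation $dY=\circ dB\,Y$, where the entries of $B$ are independent real Brownian motions and $Y(0)$ is an independent Haar orthogonal matrix.

\begin{theorem}\label{thm2}
Fix $t>0$. Assign each of the points $(p-\frac{N+1}2)t$, $p=1,\dots,N$, to one of two groups by independent fair coins. Run independent annihilating Brownian motions $\xi^+$ and $\xi^-$ from the two groups. Then
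\[
\cR(Y(t))\overset{(d)}{=}\{e^x:x\in\xi_t^+\}\cup\{-e^x:x\in\xi^-_t\}.
\]
\end{theorem}

We call a random matrix $X\in GL(N,\R)$ \emph{isotropic} if $OXO'$ has the law of $X$ for all orthogonal $O,O'$, and if $X$ is almost surely not a multiple of an orthogonal matrix. Write $X=QR$, with $Q$ orthogonal and $R$ upper triangular with positive diagonal, and put
\[
r_p=R_{N+1-p,N+1-p},\qquad r_0=0,\qquad \theta_j=\frac{r_{j+1}-r_j}{r_{j+1}+r_j}\quad(0\le j<N).
\]
For $X=G$, the $r_p$ are independent chi variables with $p$ degrees of freedom.

For a sequence $y$ of distinct real numbers, define
\begin{equation}\label{Pi}
\Pi_h(y)=\Pf\Bigl[1+\sgn(y_q-y_p)\bigl(h(y_p)h(y_q)-1\bigr)\Bigr]_{p<q}.
\end{equation}
If the length of $y$ is odd, we first append the entry $+\infty$, with $h(+\infty)=1$. The empty sequence gives $1$. Given a second sequence $a$ of distinct numbers, $\Pi_h(a;y)$ denotes $\Pi_h$ of $y$ after the relabelling that makes $a$ increasing.

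\begin{theorem}\label{thm3}
Let $X$ be isotropic.

(i) Let $\varepsilon_p$ be independent fair signs, independent of $X$, and put $a_p=\varepsilon_pp$, $y_p=\varepsilon_pr_p$. Then
\begin{equation}\label{iso}
\E\prod_{\lambda\in\cR(X)}h(\lambda)=\E\,\Pi_h(a;y).
\end{equation}

(ii) For $0<x_1<\dots<x_{2k}$, let $\nu$ be the number of eigenvalues in $[x_1,x_2)\cup\dots\cup[x_{2k-1},x_{2k})$. Then
\begin{equation}\label{parity}
\E(-1)^\nu=\E\Pf\bigl[1-\Omega(x_i,x_{i'})\bigr]_{i<i'},
\end{equation}
where
\[
\Omega(x,x')=\sum_{j=0}^{N-1}|\theta_j|\,\1\{\min(r_j,r_{j+1})<x\le\max(r_j,r_{j+1})<x'\}.
\]

(iii) For bounded Borel $\phi$ on $(0,\infty)$,
\begin{equation}\label{mean}
\E\sum_{\lambda\in\cR(X),\,\lambda>0}\phi(\lambda)=\frac14\E\Bigl[\phi(r_1)+\phi(r_N)+\sum_{j=1}^{N-1}|\theta_j|\bigl(\phi(r_j)+\phi(r_{j+1})\bigr)\Bigr].
\end{equation}
Since $-X$ has the law of $X$, it follows that $\E\,n(X)=1+\sum_{j=1}^{N-1}\E|\theta_j|$.
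\end{theorem}

We turn to the single ring model $X_N=O_ND_NO_N'$, where $O_N,O'_N$ are independent Haar orthogonal matrices and $D_N$ is deterministic and diagonal. We assume that
\begin{equation}\label{hyp}
\begin{gathered}
\text{the diagonal entries of $D_N$ lie in a fixed compact subset of $(0,\infty)$, and}\\
\text{the spectral law of $D_N^2$ tends to a law $\mu$ which is not a point mass.}
\end{gathered}
\end{equation}
Let $\mathcal S_\mu$ be the $S$-transform of $\mu$, and put $m(u)=1/\mathcal S_\mu(u-1)$ for $0<u<1$. By \cite{HL}, $m$ is analytic with $m'>0$, and the single ring law (the Brown measure of the limiting operator) has the density
\[
\rho(z)=\frac1{\pi m'(u)}\quad\text{if }|z|^2=m(u),\qquad \rho(z)=0\quad\text{off this ring}.
\]
Let $\eta$ be the bulk limit of $\cR(G)$. By \cite{TZ1}, it is the law at time $1/2$ of annihilating Brownian motions started from every point of the line. It has intensity $(2\pi)^{-1/2}$, and for $s_1<\dots<s_{2k}$,
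\begin{equation}\label{eta}
\E(-1)^{\eta([s_1,s_2)\cup\dots\cup[s_{2k-1},s_{2k}))}=\Pf\Bigl[\erfc\frac{s_{i'}-s_i}{\sqrt2}\Bigr]_{i<i'} .
\end{equation}

\begin{theorem}\label{thm4}
Assume \eqref{hyp}.

(i) For every continuous $\phi$,
\[
\lim_{N\to\infty}\frac1{\sqrt N}\,\E\sum_{\lambda\in\cR(X_N)}\phi(\lambda)=\int_\R\phi(x)\sqrt{\frac{\rho(x)}2}\,dx .
\]

(ii) For every real $x_0$ in the open ring, the point process $\sqrt{\pi N\rho(x_0)}\,(\cR(X_N)-x_0)$ converges in law to $\eta$.
\end{theorem}

\begin{cor}\label{cor1}
If $X$ and $X'$ are independent and isotropic, then
\[
\P(n(XX')=N)\ge\P(n(X)=N),\qquad \E\,n(XX')\ge\E\,n(X).
\]
In particular, for a product of independent real Ginibre matrices, both quantities are nondecreasing in the number of factors.
\end{cor}

\section{Proofs of main results}

\subsection{Proof of Theorem \ref{thm1}}

The case $t=0$ is trivial, so let $t>0$. Put $X_t=\frac{\sqrt2}{1+\tau}J_\tau=\sqrt{1+t}\,(S+\sqrt t\,W)$. With $|\cdot|$ the Hilbert--Schmidt norm, the density of $X_t$ is proportional to
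\[
g_t(X)\exp\Bigl(-\frac{|X-X^T|^2}{8t}\Bigr),\qquad g_t(X)=(1+t)^{-N^2/2}\exp\Bigl(-\frac{\tr X^2}{2(1+t)}\Bigr).
\]
The function $g_t$ depends only on the spectrum $\zeta\in\C^N$, and differentiation gives $\partial_tg_t=\frac12\Box g_t$. By Lemma \ref{lemA3}, the antisymmetric entire function $\Psi_t(\zeta)=\Delta(\zeta)g_t(\zeta)$ satisfies
\begin{equation}\label{heat}
\partial_t\Psi_t=\frac12\sum_{i=1}^N\partial_{\zeta_i}^2\Psi_t .
\end{equation}

Suppose that there are $k$ real eigenvalues and $\ell$ conjugate pairs. List them as $\zeta=(\lambda_1,\dots,\lambda_k,\bar z_1,z_1,\dots,\bar z_\ell,z_\ell)$, with $z_j$ in the upper half-plane $\C_+$. Then $|\Delta(\zeta)|=(-i)^\ell\sgn\Delta(\lambda)\,\Delta(\zeta)$. The density of $G$ is proportional to $\exp(-\frac12\tr X^2-\frac14|X-X^T|^2)$. Hence we may rescale Lemma \ref{lemA4}(iii) by $\sqrt{2t}$ and multiply by a function of the spectrum, to obtain
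\begin{multline}\label{matrixside}
\E\prod_{\lambda\in\cR(X_t)}h(\lambda)=C\sum_{k+2\ell=N}\frac1{k!\,\ell!}\int_{\R^k\times\C_+^\ell}\sgn\Delta(\lambda)\prod_{i=1}^kh(\lambda_i)\\
\times\Psi_t(\zeta)\prod_{j=1}^\ell\Bigl(-2i\erfc\frac{\im z_j}{\sqrt t}\Bigr)\,d\lambda\,d^2z ,
\end{multline}
where $C$ does not depend on $h$. The next lemma identifies a conjugate pair with an annihilated pair.

\begin{lemma}\label{pair}
Let $\psi_0(a_1,a_2)$ be an antisymmetric polynomial times $e^{-(a_1^2+a_2^2)/2}$, and let $\psi_t$ be its evolution under $\partial_t=\frac12(\partial_1^2+\partial_2^2)$. Then
\[
\int_{a_1<a_2}(\psi_0-\psi_t)\,da=-2i\int_{\C_+}\psi_t(\bar z,z)\erfc\frac{\im z}{\sqrt t}\,d^2z .
\]
\end{lemma}

\begin{proof}
Put $\varphi(u,v)=-i\psi_t(u-iv,u+iv)$ and $\omega(v)=\erfc(v/\sqrt t)$. We have
\begin{gather*}
\partial_t\varphi=\tfrac14(\partial_u^2-\partial_v^2)\varphi,\qquad \varphi(u,0)=0,\qquad \partial_v\varphi(u,0)=(\partial_2-\partial_1)\psi_t(u,u),\\
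\partial_t\omega=\tfrac14\partial_v^2\omega,\qquad\omega(0)=1 .
\end{gather*}
The function $\varphi$ is a polynomial times $e^{(v^2-u^2)/(1+t)}$, while $\omega\le e^{-v^2/t}$. So we may differentiate under the integral and integrate by parts. The right-hand side equals $2\iint\omega\varphi$, and its time derivative is
\[
\frac12\int_\R\int_0^\infty(\varphi\,\partial_v^2\omega-\omega\,\partial_v^2\varphi)\,dv\,du=\frac12\int_\R(\partial_2-\partial_1)\psi_t(u,u)\,du .
\]
The left-hand side has the derivative $-\frac12\int_{a_1<a_2}(\partial_1^2+\partial_2^2)\psi_t$, which is the same quantity. Both sides tend to $0$ as $t\to0$.
\end{proof}

The eigenvalues $a\in\R^N$ of $S$ have density proportional to $\sgn\Delta(a)\,\Psi_0(a)$. Let $y_p$ be the positions at time $t$ of independent Brownian motions started from $a_p$. We apply Lemma \ref{lemA2} and the expansion \eqref{exp}. Since $\Psi_0$ is antisymmetric, all permutations in \eqref{exp} contribute equally, and
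\begin{multline*}
\E\prod_{x\in\xi_t}h(x)=C'\sum_{k+2\ell=N}\frac1{k!\,\ell!}\int_{\R^N}\Psi_0(a)\\
\times\E_a\Bigl[\sgn\Delta(y_1,\dots,y_k)\prod_{i=1}^kh(y_i)\prod_{j=1}^\ell\frac{A_{k+2j-1,k+2j}}2\Bigr]da ,
\end{multline*}
where $A_{pq}=\sgn(a_q-a_p)-\sgn(y_q-y_p)$.

Write $\Psi_0$ as a finite sum of products of a function of $(a_1,\dots,a_k)$ and $\ell$ functions $\psi_0$ as in Lemma \ref{pair}. The expectation then factorizes. The first $k$ variables evolve by the heat semigroup. Each pair contributes
\[
\frac12\int\psi_0\,\E_aA_{12}\,da=\int_{a_1<a_2}(\psi_0-\psi_t)\,da .
\]
By Lemma \ref{pair} and \eqref{heat}, we arrive at the right-hand side of \eqref{matrixside} with $C'$ in place of $C$. Taking $h=1$ gives $C=C'$. \qed

\subsection{Proof of Theorem \ref{thm3}}

We first prove (i) when $X$ has a continuous density $f$ with compact support, using the notation of Lemma \ref{lemA4}. For a $2\times2$ matrix $Z$ with eigenvalues $\zeta,\zeta'$, put
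\[
s_{pq}(Z)=\frac{\zeta^{p-1}\zeta'^{\,q-1}-\zeta^{q-1}\zeta'^{\,p-1}}{\zeta'-\zeta}.
\]
The following lemma is the multiplicative analogue of Lemma \ref{pair}. Averages of such Schur polynomials for the Ginibre ensemble appear in \cite{SK}.

\begin{lemma}\label{block}
Let $\Phi$ be a continuous, compactly supported function of the singular values of a real $2\times2$ matrix, and put $\Phi(u,v)=\int\Phi\left(\begin{smallmatrix}u&w\\0&v\end{smallmatrix}\right)dw$. Then $\Phi(u,v)$ is symmetric and even in each variable. For distinct $p,q\ge1$,
\begin{multline*}
\frac1\pi\int_{n(Z)=0}s_{pq}(Z)\Phi(Z)\,dZ\\
=\int_{\R^2}u^{p-1}v^{q-1}\bigl[\sgn(q\sgn v-p\sgn u)-\sgn(v-u)\bigr]\Phi(u,v)\,du\,dv .
\end{multline*}
\end{lemma}

\begin{proof}
Exchanging $u$ and $v$, or changing their signs, preserves the singular values. This gives the first claim. Both sides of the identity are antisymmetric in $(p,q)$, so let $p<q$. The first sign in the bracket is then $\sgn v$. By Lemma \ref{lemA4}(i),
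\[
\frac1\pi\int_{n(Z)=2}s_{pq}\Phi\,dZ=\int u^{p-1}v^{q-1}\sgn(v-u)\Phi(u,v)\,du\,dv .
\]
It remains to integrate over all $Z$. We have $s_{pq}=(\det Z)^{p-1}H_{q-p-1}(Z)$, where $\sum_j x^jH_j(Z)=1/\det(1-xZ)$. Let $d_1,d_2$ be the singular values of $Z$. For a uniform rotation $O$, a uniform unit vector $e$ and small $x$, elementary integration over the circle gives
\[
\E\frac1{\det(1-xOZ)}=\frac1{\sqrt{(1-x^2d_1^2)(1-x^2d_2^2)}}=\E\frac1{1-x^2|Ze|^2}.
\]
A reflection changes the sign of $\det Z$ and preserves $d_1,d_2$. Therefore $\int s_{pq}\Phi\,dZ=0$ unless $p$ is odd and $q$ is even. In that case Lemma \ref{lemA4}(ii) gives
\begin{align*}
\frac1\pi\int s_{pq}\Phi\,dZ&=\frac1\pi\int|\det Z|^{p-1}|Ze_1|^{q-p-1}\Phi\,dZ\\
&=\int|u|^{p-1}|v|^{q-1}\Phi(u,v)\,du\,dv .
\end{align*}
In all cases the value is $\int u^{p-1}v^{q-1}\sgn(v)\,\Phi(u,v)\,du\,dv$. Subtraction proves the lemma.
\end{proof}

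The function $F$ of Lemma \ref{lemA4} depends on each $2\times2$ block only through its singular values. Integrating a triangular block over its corner entry gives the function $F$ of the refined block pattern. By the first claim of Lemma \ref{block}, $F(y_1,\dots,y_N)$ is therefore symmetric and even in each variable. Lemma \ref{lemA4}(ii) now shows that
\begin{equation}\label{lawy}
y\text{ has the density }c_N\prod_p|y_p|^{p-1}F(y)=c_N\sgn\Delta(a)\prod_py_p^{p-1}F(y).
\end{equation}
Here we used $\sgn\Delta(a)=\prod_p\varepsilon_p^{p-1}$.

Expanding the Vandermonde determinant, we write the Jacobian of Lemma \ref{lemA4}(i) as
\[
|\Delta'|=\frac{\sgn\Delta(\lambda)}{2^\ell}\sum_{\sigma\in\mathfrak S_N}\sgn\sigma\prod_{i=1}^k\lambda_i^{\sigma(i)-1}\prod_{j=1}^\ell s_{\sigma(k+2j-1),\sigma(k+2j)}(Z_j).
\]
Apply Lemma \ref{block} to each block, and call the $i$-th integration variable $y_{\sigma(i)}$. The bracket in Lemma \ref{block} becomes $A_{pq}$. Comparing with \eqref{exp}, we find
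\[
\E\prod_{\lambda\in\cR(X)}h(\lambda)=c_N\int\sgn\Delta(a)\,\Pi_h(a;y)\prod_py_p^{p-1}F(y)\,dy .
\]
By \eqref{lawy}, this is \eqref{iso}.

For general $X$, we condition on the singular values. Thus $X=ODO'$ with $O,O'$ Haar and $D$ fixed and not scalar. The discriminant of $X$ and the differences $r_p-r_q$ are real analytic functions of $(O,O')$. Signed permutation matrices show that they do not vanish identically on any component. So almost surely $X$ has simple spectrum and distinct $r_p$. For continuous $h$, both sides of \eqref{iso} are then expectations of bounded functions which are almost surely continuous at $X$.

We approximate $X$ by $X+\epsilon X''$, where $X''$ is independent and isotropic with a smooth compactly supported density. This proves \eqref{iso} for continuous $h$, and bounded pointwise limits give all $h$. The same approximation shows that
\begin{equation}\label{lawr}
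\text{the law of $r$ is }\prod_pr_p^{p-1}\text{ times a permutation invariant measure.}
\end{equation}

For $1\le j<N$ we have $r_{j+1}=\frac12(r_j+r_{j+1})(1+\theta_j)$. Hence \eqref{lawr} implies
\begin{equation}\label{swap}
\E\,\psi(r)=\E\,[\theta_j\psi(r)]
\end{equation}
for every bounded $\psi$ which is antisymmetric under $r_j\leftrightarrow r_{j+1}$.

We now prove (ii) and (iii). Suppose that $h=1$ on $(-\infty,0]$. By Lemma \ref{lemA1}(iv), the average of $\Pi_h(a;y)$ over the signs is
\[
L(r)=2^{-N}\sum_{I\subset\{1,\dots,N\}}\Pi_h(r_I).
\]
For increasing $r$, it equals $\prod_p\frac12(1+h(r_p))$. By Lemma \ref{lemA1}(ii),
\begin{equation}\label{rec}
L(\dots,u,v,\dots)+L(\dots,v,u,\dots)=L(\dots,u,\dots)+L(\dots,v,\dots).
\end{equation}
By induction on the length and on the number of inversions, a solution of \eqref{rec} is determined by its values on increasing sequences.

For (iii), take $h=1+\kappa\phi$ on $(0,\infty)$. The coefficient of $\kappa$ in $L$ solves \eqref{rec}, and equals $\frac12\sum_p\phi(r_p)$ for increasing $r$. Put $r_{N+1}=\infty$ and $\phi(0)=\phi(\infty)=0$. The function
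\[
\frac14\sum_{j=0}^N\sgn(r_{j+1}-r_j)\bigl(\phi(r_j)+\phi(r_{j+1})\bigr)
\]
has the same two properties, because each summand is antisymmetric in its two arguments. So the two functions agree, and \eqref{swap} gives \eqref{mean}.

For (ii), take $h=-1$ on the union of the intervals and $h=1$ elsewhere. In the exterior algebra generated by $e_1,\dots,e_{2k}$, put $\chi_j=\sum_i\1\{r_j<x_i\}e_i$. Let $\Lambda(r)$ be the coefficient of $e_1\cdots e_{2k}$ in
\begin{equation}\label{ext}
\exp\Bigl(\sum_{i<i'}e_ie_{i'}\Bigr)\prod_{j=0}^{N}(1-\chi_j\chi_{j+1}),
\end{equation}
where $\chi_{N+1}=0$. Thus $\Lambda=\Pf[1-K_{ii'}]_{i<i'}$, where $K_{ii'}$ is the coefficient of $e_ie_{i'}$ in $\sum_j\chi_j\chi_{j+1}$. If $r_j<r_{j+1}$, the $j$-th summand contributes $\1\{r_j<x_i\le r_{j+1}<x_{i'}\}$.

For increasing $r$, the entry $1-K_{ii'}$ is therefore the indicator that $[x_i,x_{i'})$ contains no $r_p$. The matrix is block diagonal, and its Pfaffian is $1$ if all blocks have even size and $0$ otherwise. This equals $L(r)$. Moreover, for one-forms $\alpha,u,v,\beta$,
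\begin{multline*}
(1-\alpha u)(1-uv)(1-v\beta)+(1-\alpha v)(1-vu)(1-u\beta)\\
=(1-\alpha u)(1-u\beta)+(1-\alpha v)(1-v\beta).
\end{multline*}
So $\Lambda$ solves \eqref{rec}, and $L=\Lambda$.

When the product in \eqref{ext} is expanded, only disjoint pairs $\{j,j+1\}$ survive. For $j\ge1$, the factor $\chi_j\chi_{j+1}$ is antisymmetric under $r_j\leftrightarrow r_{j+1}$, and $\theta_0=1$. By \eqref{swap}, replacing every $\chi_j\chi_{j+1}$ with $\theta_j\chi_j\chi_{j+1}$ does not change the expectation. This turns $K_{ii'}$ into $\Omega(x_i,x_{i'})$ and proves \eqref{parity}. \qed

\subsection{Proof of Theorem \ref{thm2}}

The solution started from the identity has a conjugation invariant law, so the law of $Y(t)$ is orthogonally bi-invariant. In It\^o form, $dY=dB\,Y+\frac12Y\,dt$. Let $V_j$ be the volume spanned by the first $j$ columns of $Y$, and let $P_j$ be the orthogonal projection onto their span. It\^o's formula gives
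\[
d\log V_j=\tr(P_j\,dB)+\tfrac12j(N-j)\,dt .
\]
We have $R_{jj}=V_j/V_{j-1}$, and the $P_j-P_{j-1}$ are mutually orthogonal projections of rank one. Hence
\[
\log r_p(t)=\bigl(p-\tfrac{N+1}2\bigr)t+b_p(t),
\]
with independent Brownian motions $b_p$. In particular the $r_p(t)$ are distinct, and $Y(t)$ is isotropic.

The numbers $a_p'=\varepsilon_p\exp((p-\frac{N+1}2)t)$ are ordered in the same way as the $\varepsilon_pp$, and $y_p=a'_pe^{b_p(t)}$. By Lemma \ref{lemA2}, the right-hand side of \eqref{iso} is the expectation of $\prod h$ over the annihilating system of the paths $a_p'e^{b_p(s)}$, $0\le s\le t$. Paths of opposite signs never meet, so this is the system in the theorem. \qed

\subsection{Proof of Theorem \ref{thm4}}

By symmetry we consider only positive eigenvalues. Put $\bar r_p=(\E r_p^2)^{1/2}$. Below, the constants $c,C>0$ do not depend on $N$ or on the indices.

\begin{lemma}\label{qr}
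(i) $\P(|r_p-\bar r_p|>s)\le2e^{-cNs^2}$ and $0\le\bar r_{p+1}-\bar r_p\le C/N$.

(ii) If $p/N\to u\in(0,1)$, then $\bar r_p^2\to m(u)$ and $N(\bar r_{p+1}^2-\bar r_p^2)\to m'(u)$.

(iii) Take a fixed number of disjoint pairs $\{j,j+1\}$ with $j/N\to u\in(0,1)$. For $p$ in these pairs, the variables $\sqrt N(r_p-\bar r_p)$ converge jointly to independent centered Gaussians of variance $m'(u)/2$.
\end{lemma}

\begin{proof}
Let $\Sigma=\Sigma^{(p)}$ be the inverse of the lower right $p\times p$ corner of $(X^TX)^{-1}$. Equivalently, it is the Schur complement of the upper left block of $X^TX$. Then
\[
r_p^2=\Sigma_{11},\qquad r_{p-1}^2=\Sigma_{22}-\Sigma_{12}^2/\Sigma_{11}.
\]
Right multiplication of $X$ by ${\rm diag}(I_{N-p},U)$, with $U$ orthogonal, preserves the law of $X$. It fixes $r_{p+1},\dots,r_N$ and conjugates $\Sigma$. So $\Sigma$ is orthogonally invariant conditionally on these variables and on its own spectrum. In particular,
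\begin{equation}\label{incr}
\E\Sigma_{12}=0,\qquad \E\,p^{-1}\tr\Sigma=\bar r_p^2,\qquad \bar r_p^2-\bar r_{p-1}^2=\E[\Sigma_{12}^2/\Sigma_{11}].
\end{equation}

By \eqref{hyp}, the spectrum of $\Sigma$ lies in $[c,C]$, and $O'_N\mapsto\Sigma$ is $C$-Lipschitz in the Hilbert--Schmidt norm. We may take $O_N'\in SO(N)$ without changing the law of $X^TX$. By Lemma \ref{lemA5}(i), the entries of $\Sigma$ are sub-Gaussian on the scale $N^{-1/2}$ around their means, and $p^{-1}\tr\Sigma$ is sub-Gaussian on the scale $(pN)^{-1/2}$. Together with \eqref{incr}, this proves (i).

Let $p/N\to u$. By Lemma \ref{lemA5}(iii), $\bar r_p^2\to m(u)$. By Lemma \ref{lemA5}(ii) and (iii), the conditional law of
\[
\sqrt N\,(\Sigma_{11}-\bar r_p^2,\ \Sigma_{22}-\bar r_p^2,\ \Sigma_{12})
\]
converges in probability to that of independent centered Gaussians with variances $2mm'$, $2mm'$ and $mm'$. Now \eqref{incr} and uniform integrability give (ii). Taking square roots gives (iii) for one pair, conditionally on all $r_q$ with larger index. Successive conditioning gives (iii) in general.
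\end{proof}

By Lemma \ref{qr}(i), every moment of $\sqrt N\theta_j$ is bounded uniformly in $1\le j<N$. If $j/N\to u$, then $\sqrt N\theta_j$ tends in law to a centered Gaussian of variance $m'(u)/(4m(u))$. Dominated convergence in \eqref{mean} yields
\begin{align*}
\frac1{\sqrt N}\E\sum_{\lambda>0}\phi(\lambda)&\longrightarrow\int_0^1\phi\bigl(\sqrt{m(u)}\bigr)\sqrt{\frac{m'(u)}{8\pi m(u)}}\,du\\
&=\int_0^\infty\phi(x)\sqrt{\frac{\rho(x)}2}\,dx .
\end{align*}
This is part (i).

For part (ii), let $x_0^2=m(u_0)$ and $\delta=(m'(u_0)/N)^{1/2}$, and let $\eta_N$ be the process $(\cR(X_N)-x_0)/\delta$. Put $w_j=(\bar r_j-x_0)/\delta$. By Lemma \ref{qr}, this sequence is nondecreasing. Its increments are at least $cN^{-1/2}$ for $j/N$ near $u_0$, and $|w_j|\ge c\sqrt N$ for the other $j$. In bounded windows,
\begin{equation}\label{mesh}
w_{j+1}-w_j=(1+o(1))\frac{\delta}{2x_0}.
\end{equation}

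Fix $s<s'$, and let $\omega_j$ be the $j$-th summand of $\Omega(x_0+\delta s,x_0+\delta s')$. It vanishes unless $r_j$ or $r_{j+1}$ is within $C\delta$ of $x_0$. Lemma \ref{qr}(i) therefore gives, for every finite $q$,
\begin{equation}\label{dom}
\|\omega_j\|_{L^q}\le C_qN^{-1/2}e^{-c_qw_j^2}\quad(j\ge1),\qquad \|\omega_0\|_{L^q}\le C_qe^{-c_qN}.
\end{equation}
If $w_j\to w$, then by Lemma \ref{qr}(iii), $(2x_0/\delta)\,\omega_j$ converges in law to
\[
|\gamma-\gamma'|\,\1\{w+\min(\gamma,\gamma')<s\le w+\max(\gamma,\gamma')<s'\},
\]
where $\gamma,\gamma'$ are independent centered Gaussians of variance $1/2$. The limits for disjoint pairs $\{j,j+1\}$ are independent. With the standard Gaussian $\Gamma=\gamma-\gamma'$, the integral over $w$ of the mean of this limit is
\[
\E\bigl[|\Gamma|\min(|\Gamma|,s'-s)\bigr]=\P(|\Gamma|<s'-s)=\erf\frac{s'-s}{\sqrt2},
\]
by Gaussian integration by parts.

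Now expand the expectation of a finite product of entries of $\Omega$ as a multiple sum over the indices $j$. By \eqref{dom} and H\"older's inequality, the terms with overlapping pairs contribute $O(N^{-1/2})$. The terms with some $|w_j|>M$ contribute an amount which tends to $0$ as $M\to\infty$, uniformly for large $N$. By \eqref{mesh}, the remaining terms form a Riemann sum. So the expectation tends to the product of the corresponding error functions.

By \eqref{parity} and \eqref{eta}, the parities of the counts of $\eta_N$ in finitely many intervals converge jointly to those of $\eta$. The same Riemann sum argument, applied to \eqref{mean}, gives
\[
\E\,\eta_N(I)\to\tfrac12|I|\,\E|\Gamma|=|I|/\sqrt{2\pi}
\]
for every bounded interval $I$.

Finally, divide a bounded interval into cells $I$ of length at most $d$. Then
\[
\E\bigl[\eta_N(I)-\1\{\eta_N(I)\text{ is odd}\}\bigr]\longrightarrow\frac{|I|}{\sqrt{2\pi}}-\frac12\erf\frac{|I|}{\sqrt2}=O(|I|^3),
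\]
and the limit is the corresponding expectation for $\eta$. Outside an event of limiting probability $O(d^2)$, every cell count thus equals its parity, both for $\eta_N$ and for $\eta$. Letting $d\to0$, we obtain joint convergence of the counts in intervals, which proves (ii). \qed

\subsection{Proof of Corollary \ref{cor1}}

Write $X'=Q'R'$. The matrix $XQ'$ has the law of $X$ and is independent of $R'$. So the vector $r$ of $XX'$ has the law of the coordinatewise product $rr'$, where $r,r'$ are the independent vectors of $X,X'$. Its coordinates are almost surely distinct, by the analyticity argument of Section 3.2, so $XX'$ is isotropic.

By \eqref{lawr}, the law of $(r,r')$ is $\prod_p(r_pr_p')^{p-1}$ times a measure invariant under simultaneous permutations. The proof of \eqref{swap} applies to this law, and gives
\[
\E|\theta_j(r)|=\E\sgn\theta_j(r)=\E\bigl[\theta_j(rr')\sgn\theta_j(r)\bigr]\le\E|\theta_j(rr')| .
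\]
The inequality for the means follows from Theorem \ref{thm3}(iii).

Next take $h$ constant in \eqref{iso} and compare the leading coefficients, using \eqref{exp}. We get
\[
\P(n(X)=N)=\E[\sgn\Delta(a)\sgn\Delta(y)].
\]
The law of $(y,r')$, multiplied by $\sgn\Delta(a)$, is $\prod_p(y_pr_p')^{p-1}M(dy,dr')$, where $M\ge0$ is invariant under simultaneous permutations. Antisymmetrization gives
\begin{align*}
\P(n(X)=N)&=\frac1{N!}\int\Delta(yr')\sgn\Delta(y)\,dM\\
&\le\frac1{N!}\int|\Delta(yr')|\,dM=\P(n(XX')=N).
\end{align*}
This completes the proof. \qed

\appendix
\section{Appendix: Tools and basic properties}

The first two lemmas use the path switching of Karlin and McGregor \cite{KM}. Pfaffian formulas of this type for annihilating systems are known; see \cite{Ma,TZ1,Sn}. We include proofs in the form needed here.

\begin{lemma}[Properties of $\Pi_h$]\label{lemA1}\ \\
(i) If $y$ is increasing, then $\Pi_h(y)=\prod_ph(y_p)$.\\
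(ii) For adjacent entries $u,v$, we have $\Pi_h(\dots,u,v,\dots)+\Pi_h(\dots,v,u,\dots)=2\Pi_h(\dots,\dots)$, where both entries are deleted on the right.\\
(iii) With $A_{pq}=\sgn(a_q-a_p)-\sgn(y_q-y_p)$,
\begin{multline}\label{exp}
\sgn\Delta(a)\,\Pi_h(a;y)=\sum_{k+2\ell=N}\frac1{k!\,\ell!\,2^\ell}\sum_{\sigma\in\mathfrak S_N}\sgn\sigma\,\sgn\Delta(y_{\sigma(1)},\dots,y_{\sigma(k)})\\
\times\prod_{i=1}^kh(y_{\sigma(i)})\prod_{j=1}^\ell A_{\sigma(k+2j-1),\sigma(k+2j)} .
\end{multline}
(iv) Suppose that $h=1$ on $(-\infty,0]$ and that the negative entries of $y$ precede the positive ones. Then deleting the negative entries does not change $\Pi_h(y)$.
\end{lemma}

\begin{proof}
Part (i) follows from $\Pf[1]_{p<q}=1$.

For (ii), write the matrix in \eqref{Pi} as $E+C(y)$, where $E_{pq}=\sgn(q-p)$. Exchanging $y_p$ and $y_{p+1}$ conjugates $C(y)$ by a transposition. Conjugation by this transposition changes the sign of a Pfaffian, and changes $E$ only by reversing its $(p,p+1)$ entry. Part (ii) follows because the Pfaffian is affine in that entry.

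For (iii), both sides are antisymmetric under simultaneous relabelling, so let $a$ be increasing. The matrix in \eqref{Pi} is $A+A'$, with $A'_{pq}=\sgn(y_q-y_p)h(y_p)h(y_q)$. Expand the Pfaffian of the sum, and use $\Pf A'_I=\sgn\Delta(y_I)\prod_{p\in I}h(y_p)$. For odd $N$, the appended row of $A$ vanishes, so the appended index always belongs to $I$.

Part (iv) follows from (i) and (ii), by induction on the length and on the number of inversions.
\end{proof}

\begin{lemma}[Annihilating paths]\label{lemA2}\ \\
Let $a_1,\dots,a_N$ be distinct, and let $b_p$ be independent Brownian motions. Put either $y_p(t)=a_p+b_p(t)$ for all $p$, or $y_p(t)=a_pe^{b_p(t)}$ for all $p$, with $a_p\neq0$ in the second case. Let $\xi_t$ be the set of survivors when the paths annihilate in pairs on meeting. Then
\[
\E\prod_{x\in\xi_t}h(x)=\E\,\Pi_h(a;y(t)).
\]
\end{lemma}

\begin{proof}
We use induction on $N$, with $a$ increasing. If no collision occurs before time $t$, Lemma \ref{lemA1}(i) applies. Otherwise the first collision almost surely involves exactly one pair, with adjacent labels. By the strong Markov property, exchanging the futures of these two paths preserves the law. Lemma \ref{lemA1}(ii) then lets us delete both paths from $\Pi_h$. The other paths are still in their original order, and the induction hypothesis applies from the collision time onward.
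\end{proof}

\begin{lemma}[The hermiticity operator, \cite{HC,Y}]\label{lemA3}\ \\
For a symmetric holomorphic function $g$ of the spectrum $\zeta$, at matrices with simple spectrum,
\[
\Box g=\Delta(\zeta)^{-1}\sum_i\partial_{\zeta_i}^2\bigl(\Delta(\zeta)g\bigr).
\]
\end{lemma}

\begin{proof}
The operator $\Box$ is invariant under conjugation by $GL(N,\C)$, so we may work at a diagonal matrix. Implicit differentiation of the characteristic polynomial gives
\[
\partial_{X_{kl}}\zeta_i=\delta_{ik}\delta_{il},\qquad \Box\zeta_i=2\sum_{j\ne i}(\zeta_i-\zeta_j)^{-1}=2\,\partial_{\zeta_i}\Delta/\Delta .
\]
These yield the terms carrying $\tau$ in \eqref{sde}. The claim follows from the chain rule and $\sum_i\partial_{\zeta_i}^2\Delta=0$.
\end{proof}

\begin{lemma}[Real Schur and QR decompositions, \cite{Ed,LS,Mu}]\label{lemA4}\ \\
Let $f$ be an orthogonally bi-invariant function on $\R^{N\times N}$, continuous with compact support. For a block diagonal matrix $Z$, put $F(Z)=\int f(Z+T)\,dT$, where $T$ runs over the strictly block upper triangular matrices. Let $c_N$ be the volume of the real flag manifold, so that $c_2=\pi$. Let $k+2\ell=N$.\\
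(i) On $\{n(X)=k\}$, the spectrum has the same distribution under $f(X)\,dX$ as under
\[
\frac{c_N}{k!\,\ell!\,\pi^\ell}\,|\Delta'|\,F(\lambda_1,\dots,\lambda_k,Z_1,\dots,Z_\ell)\,d\lambda\,dZ .
\]
Here $\lambda_i\in\R$, the $Z_j$ are real $2\times2$ matrices with $n(Z_j)=0$, and $\Delta'$ is the product of the differences of eigenvalues in different blocks.\\
(ii) The image of $f(X)\,dX$ under $X\mapsto r$ is $2^Nc_N\prod_pr_p^{p-1}F(r_N,\dots,r_1)\,dr$.\\
(iii) On $\{n(G)=k\}$, the unordered eigenvalues of $G$ have, on $\R^k\times\C_+^\ell$, the density
\[
\frac{C_N}{k!\,\ell!}\,|\Delta(\zeta)|\,e^{-\sum_i\zeta_i^2/2}\prod_{j=1}^\ell2\erfc(\sqrt2\,\im z_j),
\]
where $C_N$ depends only on $N$.
\end{lemma}

\begin{lemma}[Haar orthogonal matrices]\label{lemA5}\ \\
(i) If $\phi$ is $L$-Lipschitz on $SO(N)$ for the Hilbert--Schmidt norm, then $\P(|\phi-\E\phi|>s)\le2e^{-cNs^2/L^2}$ \cite{Me}.\\
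(ii) Let $\Sigma$ be an orthogonally invariant symmetric $p\times p$ matrix with a bounded deterministic spectrum. Suppose that the spectrum has mean $\alpha_p$ and variance tending to $\beta$. Then $\sqrt p\,(\Sigma_{11}-\alpha_p,\Sigma_{22}-\alpha_p,\Sigma_{12})$ tends to a vector of independent centered Gaussians with variances $2\beta,2\beta,\beta$.\\
(iii) Assume \eqref{hyp}, and let $p/N\to u\in(0,1)$. The spectral law of the inverse of a $p\times p$ principal corner of $(X_N^TX_N)^{-1}$ converges in probability to a law with mean $m(u)$ and variance $u\,m(u)m'(u)$.
\end{lemma}

\begin{proof}
For (ii), obtain the first two Haar columns by applying the Gram--Schmidt procedure to two Gaussian vectors, and use Lindeberg's theorem.

For (iii), convergence follows from asymptotic freeness \cite{CS} and (i). Free compression by a projection of trace $u$ changes an $S$-transform $\mathcal S(z)$ into $\mathcal S(uz)$, by multiplicativity. Inversion changes it into $1/\mathcal S(-1-z)$ \cite{HS}. Inverting, compressing and inverting again, we obtain
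\[
\mathcal S_\mu(u-1+uz)=1/m(u+uz).
\]
A law with mean $\alpha$ and variance $\beta$ has the $S$-transform $\alpha^{-1}-\beta\alpha^{-3}z+O(z^2)$, and the claim follows.
\end{proof}

\end{document}
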